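\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CR}{\mathcal R}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dee}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Small deviations of random multiplicative functions]{Sharp small deviation bounds for partial sums of random multiplicative functions}
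\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a Steinhaus or Rademacher random multiplicative function, and fix $1/3<\theta<1/2$. We show that the partial sums of $f$ have root mean square at most $x^\theta$ on $[x/e,x]$ with probability $e^{-H}$, where
$$
 H\asymp\frac{x^{1-2\theta}}{\sqrt{\log\log x}}.
$$
For a random walk the denominator is absent. The upper bound for the probability holds for all $0<\theta<1/2$, even when the values of $f$ at the primes up to $x^{1-\eps}$ are prescribed arbitrarily. Thus critical multiplicative chaos governs the chance of a power saving over squareroot cancellation.
\end{abstract}

\maketitle

\section{Introduction}

Let $(f(p))_p$ be independent random variables indexed by the primes. If they are uniform on the unit circle and $f$ is completely multiplicative, then $f$ is called a Steinhaus random multiplicative function. If they are uniform on $\{\pm1\}$ and $f$ is multiplicative with squarefree support, then $f$ is called a Rademacher random multiplicative function. The latter is Wintner's model \cite{Wintner} for the M\"obius function. Put
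$$
 M_f(u)=\sum_{n\le u}f(n),\qquad
 \|G\|_x=\left(\int_{x/e}^x|G(u)|^2\frac{\mathrm du}u\right)^{1/2}.
$$

Harper \cite{HarperLow} showed that in both models
\begin{equation}\label{eq:first}
 \E|M_f(x)|\asymp\frac{\sqrt x}{(\log\log x)^{1/4}}.
\end{equation}
By work of Harper \cite{HarperFluct} and of Durkan and Pearce-Crump \cite{DPC}, the largest fluctuations almost surely have size $\sqrt x(\log\log x)^{1/4+o(1)}$. We consider the opposite extreme, and ask how often a multiplicative function saves a power of $x$ over squareroot cancellation throughout a long interval.

\begin{thm}\label{thm:main}
Let $f$ be a Steinhaus or Rademacher random multiplicative function, and let $\eps>0$. For all large $x$, uniformly for $x^{1/3+\eps}\le D\le x^{1/2-\eps}$,
$$
 -\log\P\big(\|M_f\|_x\le D\big)\asymp_\eps\frac{x}{D^2\sqrt{\log\log x}}.
$$
\end{thm}

One half of this holds in a wider range, and needs very little randomness.

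\begin{thm}\label{thm:upper}
For every $\eps>0$ there is $c>0$ such that the following holds in both models, for large $x$ and $x^\eps\le D\le x^{1/2-\eps}$. Prescribe the values $f(p)$ for $p\le x^{1-\eps}$ arbitrarily, and choose the others at random. Then, for every function $G$ with $\|G\|_x<\infty$,
$$
 \P\big(\|M_f-G\|_x\le D\big)\le\exp\left(-\frac{cx}{D^2\sqrt{\log\log x}}\right).
$$
\end{thm}

In the Rademacher model these are counting statements.

\begin{cor}\label{cor:count}
Let $N_\theta(x)$ be the number of ways to choose signs $(f(p))_{p\le x}$ so that $\|M_f\|_x\le x^\theta$. For fixed $0<\theta<1/2$ and large $x$,
$$
 N_\theta(x)\le2^{\pi(x)}\exp\left(-c_\theta\frac{x^{1-2\theta}}{\sqrt{\log\log x}}\right).
$$
The same bound holds for the number of choices with $\max_{u\le x}|M_f(u)|\le x^\theta$. If $\theta>1/3$, the bound for $N_\theta(x)$ is sharp apart from the value of $c_\theta>0$.
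\end{cor}

\begin{proof}
Take $D=x^\theta$ and $G=0$ in the two theorems, and note that $\|M_f\|_x\le\max_{u\le x}|M_f(u)|$.
\end{proof}

\subsection{Comparison with random walks}

A simple random walk stays within $D$ of the origin for $x$ steps with probability $\exp(-(\pi^2/8+o(1))x/D^2)$; see \cite{Chung,Mogulskii}. The walk moves a distance $D$ in about $D^2$ steps, and pays a constant factor on each such stretch.

The same reasoning might seem to apply to $M_f$. On intervals of length $D^2\le x^{1-2\eps}$, its increments are asymptotically Gaussian with the variance predicted by orthogonality \cite{CS,SX}. The saving in \eqref{eq:first} is visible only in intervals of length $x^{1-o(1)}$; see \cite{HSX}. Theorem \ref{thm:main} shows that this reasoning fails, and that
$$
 -\log\P\big(\|M_f\|_x\le D\big)\asymp\left(\frac{\E|M_f(x)|}{D}\right)^2.
$$
The explanation is spectral. Almost all of the variance of a short increment is carried by a small proportion of the frequencies, and these can be cancelled cheaply.

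\subsection{What remains open}

We do not determine the constant in Theorem \ref{thm:main}, and we do not treat $D=x^{1/2-o(1)}$. Our lower bound for the probability concerns the mean square, and we do not prove it for the maximum. The restriction $D\ge x^{1/3+\eps}$ comes from Lemma \ref{lem:steer}.

\subsection*{Related work}

The almost sure bound of \cite{DPC} was obtained independently by Verreault \cite{Verreault}, and Buraczewski and Iksanov \cite{BI} have since proved a self-normalised law of the iterated logarithm. Gorodetsky and Wong \cite{GW} found the limit law of $M_f(x)$ in the Steinhaus model. That the partial sums are unbounded for every realisation follows from Tao's work \cite{Tao} in the Steinhaus model, and is proved in \cite{Aymone,KMPT} in the Rademacher model. Klurman, Munsch and Sun \cite{KMS} construct multiplicative functions with very small logarithmic means at individual points.

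Proposition \ref{prop:chaos} below is a close relative of Harper's bounds for low moments of character sums and zeta sums \cite{HarperTypical,HarperLower}. We need a version for local mean squares that is uniform in a multiplicative twist, so we give a proof. The idea of conditioning on a few short prime sums is taken from \cite{HarperTypical}, and the use of barriers in this setting from \cite{HarperLow,HarperLower}. Conditional hypercontractivity on a range of primes is used in the spirit of \cite{DPC}.

\section{Proof outline}\label{sec:outline}

Fix $\eps>0$, which we may assume is less than $1/100$. Implied constants may depend on $\eps$, and $x$ is large. Throughout,
$$
 L=\log\log x,\qquad T=\frac{x}{D^2\sqrt L},\qquad z=x^{\eps/10},\qquad y_*=\exp\big((\log x)^{1/100}\big).
$$
An integer is $y$-smooth if all its prime factors are at most $y$, and $y$-rough if they all exceed $y$. Let $\Psi_f(u,y)$ be the sum of $f(n)$ over $y$-smooth $n\le u$. Let $\CH$ be the Hilbert space with norm $\|\cdot\|=\|\cdot\|_x$, taken to be real in the Rademacher model. In $\CH$ we have
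\begin{equation}\label{eq:linear}
 M_f=Y+\sum_{x/z<p\le x}f(p)v_p,\qquad Y(u)=\Psi_f(u,x/z),\qquad v_p(u)=M_f(u/p).
\end{equation}
Here $Y$ depends only on the primes up to $x/z$, and the $v_p$ only on the primes up to $z$. Both theorems rest on the spectrum of the covariance operator
$$
 \Sigma G=\sum_{x/z<p\le x}\langle G,v_p\rangle v_p.
$$

The primes up to $z$ carry too little randomness to be treated as typical on events of probability $e^{-T}$. We therefore average over the frequency instead. Put
$$
 A_y(t)=\sum_{\substack{n\le z\\ n\ y\text{-smooth}}}\frac{f(n)}{n^{1/2+it}},
$$
$$
 I_y(\tau)=\frac1{\log y}\int_\tau^{\tau+1}|A_y(t)|^2\dee t,\qquad
 W_y(\tau)=\frac1{\log y}\int_\R\frac{|A_y(t)|^2}{1+(t-\tau)^2}\dee t.
$$
Let $\rho_K$ be the probability measure on $\R$ with density $\frac1{2\pi K}\big(\frac{\sin(\tau/2K)}{\tau/2K}\big)^2$.

\begin{prop}\label{prop:chaos}
There is $c>0$ such that, for every realisation of $f$ and every $K\ge z^6$,
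\begin{gather}
 \int W_y(\tau)^{2/3}\dee\rho_K(\tau)\ll L^{-1/3}\qquad(y\in\{y_*,z\}),\label{eq:chaos-up}\\
 \rho_K\{\tau:I_z(\tau)\ge cL^{-1/2}\}\ge c.\label{eq:chaos-low}
\end{gather}
\end{prop}

This is proved in Section \ref{sec:chaos}. It yields $\gg T$ nearly independent directions in which the prime sum in \eqref{eq:linear} has variance $\gg D^2/T$. Theorem \ref{thm:upper} follows in Section \ref{sec:upper}.

For the lower bound we bias the large primes so that they cancel both $Y$ and their own fluctuations. Put $\gamma=D^2/T$, and define a second norm on $\CH$ by
\begin{equation}\label{eq:cost}
 \|G\|_*^2=\langle(\gamma+\Sigma)^{-1}G,G\rangle
 =\min_{(b_p)}\left(\sum_p|b_p|^2+\frac1\gamma\Big\|G-\sum_pb_pv_p\Big\|^2\right).
\end{equation}
Lemma \ref{lem:steer} shows that the price of the bias is $\|Y\|_*^2+\log\det(1+\Sigma/\gamma)$.

\begin{prop}\label{prop:cost}
If $x^{1/3+\eps}\le D\le x^{1/2-\eps}$, then $\E\log\det(1+\Sigma/\gamma)\ll T$ and $\E\|Y\|_*\ll\sqrt T$.
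\end{prop}

The second bound is the main difficulty, since we do not know that $\Sigma$ is large at every frequency. In Section \ref{sec:lower} we split $Y$ into layers, and use M\"obius inversion to write each layer as a superposition of dilates of $M_f$ itself. The layers shrink fast enough to absorb the loss in the inversion.

\section{Preliminaries}

We write $\CF_y$ for the $\sigma$-algebra generated by the values at the primes $p\le y$.

\subsection{Probabilistic tools}

The first lemma is the multiplicative form of Bonami's inequality; see \cite{Bonami,DPC}.

\begin{lem}\label{lem:hyper}
In either model, for every positive integer $m$,
$$
 \E\Big|\sum_na_nf(n)\Big|^{2m}\le\Big(\sum_n|a_n|^2\tau_{2m-1}(n)\Big)^m.
$$
The same holds conditionally on $\CF_y$ if the $a_n$ are $\CF_y$-measurable and supported on $y$-rough integers.
\end{lem}

In the next two lemmas the variables $\xi_1,\dots,\xi_N$ are independent, and are either all uniform on the unit circle or all uniform on $\{\pm1\}$.

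\begin{lem}\label{lem:ball}
For every nonzero complex matrix $B$ with $N$ columns and every vector $b$,
$$
 \P\big(|B\xi-b|<\tfrac12\|B\|_{\rm HS}\big)\le2\exp\big(-c\|B\|_{\rm HS}^2/\|B\|_{\rm op}^2\big),
$$
where $c>0$ is absolute.
\end{lem}

\begin{proof}
For signs and real matrices this is a result of Lata\l a et al., in the form \cite[Corollary 2.4]{RV}. For complex matrices, stack the real and imaginary parts. For variables on the circle, insert independent signs and condition on the original variables.
\end{proof}

The next lemma goes in the other direction. Its proof uses the linear-quadratic regulator of control theory, with the cost measured by relative entropy.

\begin{lem}\label{lem:steer}
Let $Y,v_1,\dots,v_N$ lie in a Hilbert space, which is real if the $\xi_j$ are signs. Let $\Sigma=\sum_j\langle\cdot,v_j\rangle v_j$, $\gamma>0$ and $H\ge1$. Suppose that
$$
 \langle(\gamma+\Sigma)^{-1}Y,Y\rangle+\log\det(1+\Sigma/\gamma)\le H,\qquad\max_j\|v_j\|^2\le\frac\gamma{1000H}.
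$$
Then $\P\big(\|Y+\sum_j\xi_jv_j\|^2\le4\gamma H\big)\ge e^{-10H}$.
\end{lem}

\begin{proof}
Put $S_j=Y+\sum_{k\le j}\xi_kv_k$ and $R_j=(\gamma+\sum_{k>j}\langle\cdot,v_k\rangle v_k)^{-1}$, and let
$$
 \Phi_j=\langle R_jS_j,S_j\rangle,\qquad a_j=\langle R_jv_j,v_j\rangle,\qquad u_j=\langle R_jS_{j-1},v_j\rangle.
$$
Then $a_j\le1/(1000H)$. The formulae for a rank one perturbation give $R_{j-1}v_j=R_jv_j/(1+a_j)$, $\prod_j(1+a_j)=\det(1+\Sigma/\gamma)$, and
\begin{equation}\label{eq:riccati}
 \Phi_j=\Phi_{j-1}+\frac{|u_j|^2}{1+a_j}+2\re(\overline{\xi_j}u_j)+a_j.
\end{equation}
In particular $\Phi_0+\sum_ja_j\le2H$. Cauchy--Schwarz for the form $R_{j-1}$ gives $|u_j|^2\le a_j(1+a_j)\Phi_{j-1}$.

Let $\nu$ be the first $j$ with $\Phi_j>4H$, or $N$ if there is none. For $j\le\nu$ we have $|u_j|\le1/4$. Define a measure $\mathbb Q$ by giving $\xi_j$ the conditional density $1-\vartheta\re(\overline{\xi_j}u_j)$ for $j\le\nu$, and density $1$ afterwards. Here $\vartheta=1$ for signs and $\vartheta=2$ on the circle, so that $\re(\overline{\xi_j}u_j)$ has conditional mean $-|u_j|^2$. By \eqref{eq:riccati},
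$$
 \E_{\mathbb Q}\Big[\Phi_\nu+\sum_{j\le\nu}|u_j|^2\Big]\le2H.
$$
Hence the event $E=\{\Phi_N\le4H\}$ satisfies $\mathbb Q(E)\ge1/2$, and the relative entropy of $\mathbb Q$ with respect to $\P$ is at most $\E_{\mathbb Q}\sum_{j\le\nu}\vartheta|u_j|^2\le4H$. The entropy inequality gives $\mathbb Q(E)\log(1/\P(E))\le4H+\log2$. Since $\Phi_N=\|S_N\|^2/\gamma$, the lemma follows.
\end{proof}

A crude ballot estimate will be enough for us.

\begin{lem}\label{lem:ballot}
Let $(S_k)_{k\le N}$ be a walk with independent centred steps $\eta_k$, where $\E\eta_k^2\gg1$ and $\E e^{|\eta_k|}\ll1$. If $a\ge\log2N$, then $\P(\min_kS_k\ge-a)\ll a/\sqrt N$.
\end{lem}

\begin{proof}
We may assume $a\le\sqrt N$. Let $\nu$ be the exit time from $[-a,\sqrt N]$, capped at $N$, and let $b=\max|\eta_k|$, so that $\E b^2\ll a^2$. Since $\E S_\nu=0$ and $S_\nu\ge-a-b$, we have $\E|S_\nu|\ll a$. Since $|S_\nu|\le\sqrt N+b$, we have $\E\nu\ll\E S_\nu^2\ll a\sqrt N$. The event in question forces $S_\nu>\sqrt N$ or $\nu=N$, and Markov's inequality applies to both.
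\end{proof}

\subsection{Number-theoretic estimates}

Rankin's trick gives, for fixed $m$ and large $y$,
\begin{equation}\label{eq:rankin}
 \sum_{\substack{n>N\\ n\ y\text{-smooth}}}\frac{\tau_m(n)}n\ll(\log y)^m\exp\left(-\frac{\log N}{\log y}\right).
\end{equation}
The prime number theorem gives
\begin{equation}\label{eq:primesum}
 \sum_{a<p\le b}\frac1{p^{1+id}}\ll\frac1{|d|\log a}\qquad(2\le a<b,\ 0<|d|\le2).
\end{equation}
The next lemma collects theorems of Ingham \cite{Ingham} and Shiu \cite{Shiu}.

\begin{lem}\label{lem:short}
Let $J\subset[1,x]$ be an interval with $|J|\ge x^{0.65}$. Then $J$ contains $\gg|J|/\log x$ primes. If $g\ge0$ is multiplicative and at most $C$ on prime powers, then
$$
 \sum_{n\in J}g(n)\ll_C\frac{|J|}{\log x}\exp\Big(\sum_{p\le x}\frac{g(p)}p\Big).
$$
\end{lem}

\begin{lem}\label{lem:sieve}
Let $K\ge1$ and $Kx^\eps\le w\le x$. If $\tau$ runs over points of $\tau_0+\Z$ with $|\tau|\ll K$, then
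$$
 \sum_{w/e<p\le w}\Big|\sum_\tau\alpha_\tau p^{-i\tau}\Big|^2\ll\frac w{\log x}\sum_\tau|\alpha_\tau|^2.
$$
\end{lem}

\begin{proof}
Cut the range of $\log p$ into $\lceil K\rceil$ equal intervals. By Brun--Titchmarsh each accounts for $\ll w/(K\log x)$ primes. If $S(v)=\sum_\tau\alpha_\tau e^{-i\tau v}$, the maximum of $|S|^2$ on such an interval is $\ll\int(K|S|^2+|SS'|)$. Sum over the intervals and use orthogonality on an interval of length $2\pi$.
\end{proof}

\subsection{Random Euler products}\label{sec:euler}

Here and in Section \ref{sec:chaos} we allow arbitrary values $f(p)=\omega_p$ on the unit circle, keeping $f$ either completely multiplicative or supported on squarefree integers. We write $\bP$, $\bE$ and $\|\cdot\|_q$ for probability, expectation and norms when the $\omega_p$ are independent and uniform. Put
$$
 F_y(h)=\sum_{n\ y\text{-smooth}}\frac{f(n)}{n^{1/2+ih}},\qquad
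 X_y(h)=\re\sum_{p\le y}\frac{\omega_p}{p^{1/2+ih}},\qquad
 V_y=\int_0^1\frac{|F_y(h)|^2}{\bE|F_y(h)|^2}\dee h.
$$
Note that $\bE|F_y(h)|^2\asymp\log y$. Call a random variable $\Xi\ge1$ \emph{moderate} if $\bE\Xi^a\ll_a1$ for all $a$.

Up to $O(1)$, the difference $\log|F_y(h)|-X_y(h)$ equals $\pm\frac12\re\sum_{p\le y}\omega_p^2p^{-1-2ih}$. This sum and its derivative are uniformly subgaussian, by Hoeffding's inequality. The bound $\sup|g|\le\int_0^1(|g|+|g'|)$ and Jensen's inequality therefore give a moderate $\Xi$ with
\begin{equation}\label{eq:moderate}
 \Xi^{-1}e^{2X_y(h)}\le|F_y(h)|^2\le\Xi e^{2X_y(h)}\qquad(0\le h\le1).
\end{equation}

\begin{lem}\label{lem:harper}
For fixed $2/3\le q<1$ and large $y$, we have $\bE V_y^q\ll_q(\log\log y)^{-q/2}$. Moreover $\bP(V_y\ge c(\log\log y)^{-1/2})\ge c$ for an absolute $c>0$.
\end{lem}

\begin{proof}
By \eqref{eq:moderate} and H\"older's inequality we may assume that $f$ is completely multiplicative. The upper bound is then proved in \cite[Section 4.1]{HarperLow}. By \cite[Theorem 1]{HarperLow}, $\bE|M_f(u)|^{4/3}\gg u^{2/3}(\log\log u)^{-1/3}$. Concavity gives the first inequality in
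$$
 (\log\log y)^{-1/3}\ll\bE\left(\frac1{\log y}\int_{\sqrt y}^y|M_f(u)|^2\frac{\mathrm du}{u^2}\right)^{2/3}
 \ll\bE\left(\frac1{\log y}\int_\R\frac{|F_y(t)|^2}{1+t^2}\dee t\right)^{2/3}\ll\bE V_y^{2/3}.
$$
The second is Parseval's identity, and the third uses subadditivity and translation invariance. Comparing with the upper bound for $q=3/4$, as in the Paley--Zygmund inequality, completes the proof.
\end{proof}

\section{Critical chaos for a fixed multiplicative function}\label{sec:chaos}

\subsection{A transfer principle}

Extend $\omega$ completely multiplicatively. A \emph{polynomial of height $H$} is a linear combination of the functions $\omega(a)\overline{\omega(b)}$ with $a,b\le H$. Call a law $\bP'$ for $\omega$ \emph{admissible} if $\bE'G=\bE G$ for every polynomial $G$ of height $z^6$.

The Fourier transform of $\rho_K$ vanishes outside $(-1/K,1/K)$, and $|\log(a/b)|>1/K$ for distinct $a,b\le K$. So, for any fixed unimodular $g(p)$ and any $K\ge z^6$, the law of $\omega_p=g(p)p^{-i\tau}$ under $\rho_K$ is admissible. Since $W_y(\tau)\ll\sum_{\ell\in\Z}I_y(\tau+\ell)/(1+\ell^2)$, Proposition \ref{prop:chaos} will follow by subadditivity once we show that every admissible law satisfies
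\begin{gather}
 \bP'(I_y(0)>\lambda L^{-1/2})\ll\lambda^{-3/4}\qquad(\lambda\ge1,\ y\in\{y_*,z\}),\label{eq:tail}\\
 \bP'(I_z(0)\ge cL^{-1/2})\ge c.\label{eq:positive}
\end{gather}

Call a function $\Theta(\omega)\in[0,1]$ \emph{tame} if there are real polynomials $\Theta^\flat,\Theta^\sharp$ of height $z$ such that $|\Theta-\Theta^\flat|\le\Theta^\sharp$ everywhere and $\|\Theta^\sharp\|_4\le e^{-L^2}$.

\begin{lem}\label{lem:transfer}
{\rm(a)} Let $\Theta_1,\Theta_2$ be tame, and let $G\ge0$ be a polynomial of height $z^4$ with $\|G\|_2\le(\log x)^{O(1)}$. Then $\bE'G\Theta_1\Theta_2=\bE G\Theta_1\Theta_2+O(e^{-L^2/2})$ for every admissible law.

{\rm(b)} Let $B\ge1$, and let $\Phi\colon\R^M\to[0,1]$ have Fourier transform supported in $[-B,B]^M$. Let $X_1,\dots,X_M$ each have the form $X_{y'}(h)$ with $y'\le y$. If $4B^2M^2L^2\log y\le\log z$, then $\Phi(X_1,\dots,X_M)$ is tame.
\end{lem}

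\begin{proof}
For (a), use $|\Theta_1\Theta_2-\Theta_1^\flat\Theta_2^\flat|\le\Theta_1^\sharp+\Theta_2^\sharp+\Theta_1^\sharp\Theta_2^\sharp$. After multiplication by $G$, the main term and the error bound are polynomials of height $z^6$. Their means may be computed under $\bP$, where Cauchy--Schwarz bounds the error.

For (b), let $k=\lceil B^2M^2L^2\rceil$ and let $\Theta^\flat$ be the Taylor polynomial of degree $2k-1$. The function $t\mapsto\Phi(tX_1,\dots,tX_M)$ has exponential type at most $B\sum|X_j|$. By Bernstein's inequality we may take
$$
 \Theta^\sharp=\frac{(BM)^{2k}}{(2k)!}\cdot\frac1M\sum_jX_j^{2k}.
$$
Both polynomials have height $y^{2k}\le z$. Hoeffding's inequality gives $\|X_j\|_{8k}\ll\sqrt{kL}$, so $\|\Theta^\sharp\|_4\le(CB^2M^2L/k)^k\le e^{-L^2}$.
\end{proof}

\subsection{The upper tail}

\begin{lem}\label{lem:cutoff}
For $1\le\lambda\le L^2$ there is a tame, $\CF_{y_*}$-measurable function $\Theta_\lambda$ with
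$$
 \bE(1-\Theta_\lambda)\ll\lambda^{-3/4},\qquad
 \bE V_{y_*}\Theta_\lambda\ll\lambda^{1/4}L^{-1/2},\qquad
 \bE V_{y_*}^2\Theta_\lambda\ll\lambda^2L^{-1}.
$$
\end{lem}

\begin{proof}
Write $V=V_{y_*}$, $X=X_{y_*}$ and $M=\lceil\log^3y_*\rceil$, and put
$$
 U=\frac1{M\log y_*}\sum_{j=1}^Me^{2X(j/M)}.
$$
On an interval of length $1/M$ the oscillation of $X$ is at most $(M^{-1}\int_0^1|X'|^2)^{1/2}$, and $X'(h)/\log y_*$ is uniformly subgaussian. With \eqref{eq:moderate}, this gives $\Xi^{-1}U\le V\le\Xi U$ for a moderate $\Xi$.

Consider the function equal to $1$ for $U\le\lambda L^{-1/2}$, to $0$ for $U\ge e\lambda L^{-1/2}$, and linear in $\log U$ between. As a function of the vector $(X(j/M))_j$ it is $2$-Lipschitz for the maximum norm. Convolve it in each variable with a probability density that has Fourier support in $[-M^2,M^2]$ and first absolute moment $O(M^{-2})$. This changes it by $O(1/M)$. The result $\Theta_\lambda$ is tame by Lemma \ref{lem:transfer}(b), since $M^6\log y_*\ll(\log x)^{1/5}$.

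Now $1-\Theta_\lambda\le(\Xi VL^{1/2}/\lambda)^{3/4}+O(1/M)$, and
$$
 V\Theta_\lambda\ll V^{3/4}(\Xi\lambda L^{-1/2})^{1/4}+V/M,\qquad
 V^2\Theta_\lambda\ll\Xi^2\lambda^2L^{-1}+V^2/M.
$$
The lemma follows from H\"older's inequality, Lemma \ref{lem:harper} with $q=4/5$, and the bounds $\bE V=1$ and $\bE V^2\ll\log^2y_*$.
\end{proof}

Put $y_k=\exp(e^k)$, $\Delta=\lceil L^{1/10}\rceil$ and $k_0=\lfloor L/400\rfloor$. Let $\CK$ be the set of numbers $k_0+j\Delta$, $j\ge0$, that do not exceed $\log\log z-\Delta$, and let $k_1=\max\CK$. Abbreviate $F=F_{y_{k_1}}$.

Let $\psi$ be the even trapezoidal function equal to $1$ on $[0,1-L^{-2}]$ and $0$ on $[1,\infty)$. Then $\psi(s)=\int\check\psi(v)e^{-ivs}\dee v$ with $\check\psi(v)\ll\min(1,L^2v^{-2})$. Define
\begin{equation}\label{eq:R}
 R(h)=\sum_{r\ y_{k_1}\text{-rough}}\frac{f(r)}{r^{1/2+ih}}\psi\Big(\frac{\log r}{\log z}\Big)
 =\int_\R\frac{F_z}{F}\Big(h+\frac v{\log z}\Big)\check\psi(v)\dee v.
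\end{equation}
The coefficients of $A_z$ and $FR$ at $n$ can differ only if $|\log n/\log z-1|\le L^{-2}$, or if the $y_{k_1}$-smooth part of $n$ exceeds $z^{1/L^2}$ and its rough part is at most $z$. Since $\log z\ge e^\Delta\log y_{k_1}$, Lemma \ref{lem:hyper} and \eqref{eq:rankin} give
\begin{equation}\label{eq:approx}
 \|A_z(h)-F(h)R(h)\|_2^2\ll L^{-2}\log z,\qquad
 \|A_y(h)-F_y(h)\|_4\ll e^{-L^2}\quad(y\in\{y_*,y_{k_1}\}).
\end{equation}
In particular $\bE|F|^2\,\bE|R|^2\asymp\log z$.

\begin{proof}[Proof of \eqref{eq:tail}]
For $\lambda>L^2$ use Markov's inequality and $\bE'I_y(0)\ll1$. For $\lambda\le L^2$, independence and \eqref{eq:approx} give $\bE I_y(0)\Theta_\lambda\ll\bE V_{y_*}\Theta_\lambda+L^{-2}$. The probability in \eqref{eq:tail} is at most
$$
 \bE'(1-\Theta_\lambda)+\lambda^{-1}L^{1/2}\bE'I_y(0)\Theta_\lambda,
$$
which is $O(\lambda^{-3/4})$ by Lemmas \ref{lem:transfer} and \ref{lem:cutoff}.
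\end{proof}

\subsection{A barrier}

Let $\chi$ be the convolution of $\ind_{[-L^2,0]}$ with the probability density proportional to $(\sin(10u)/10u)^{2\lceil L^2\rceil}$. Then $0\le\chi\le1$, and
$$
 \chi(u)\le e^{-L^2}\quad(u\ge1),\qquad\chi(u)\ge1-e^{-L^2}\quad(1-L^2\le u\le-1).
$$
Its Fourier transform is $O(L^2)$ and is supported in an interval $[-CL^2,CL^2]$. Put
$$
 S_k(h)=k-X_{y_k}(h),\qquad w(h)=\prod_{k\in\CK}\chi\big(L^{1/5}-S_k(h)\big).
$$
By Lemma \ref{lem:transfer}(b), both $w(h)$ and $w(h_1)w(h_2)$ are tame. Define
$$
 Z(h)=\frac{|F(h)R(h)|^2w(h)}{\bE|F|^2\,\bE|R|^2},\qquad
 \widetilde V=\int_0^1Z(h)\dee h,\qquad
 \overline V=\bE[\widetilde V\mid\CF_{y_*}].
$$
Let $\widetilde V_0$ be defined like $\widetilde V$, with $R$ replaced by $1$. By independence $\overline V=\bE[\widetilde V_0\mid\CF_{y_*}]\le V_{y_*}$.

\begin{lem}\label{lem:keep}
Under $\bP$, the variable $L^{1/2}(V_{y_{k_1}}-\widetilde V_0)$ tends to zero in probability.
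\end{lem}

\begin{proof}
We have $\bE e^{2X_y(h)}\ll\log y$. Under the measure tilted by $e^{2X_y(h)}$, the derivative $X_y'(h)$ is a sum of independent centred terms with total variance $O(\log^2y)$. Hence
$$
 \bE\sup_{0\le h\le1}e^{2X_y(h)}\le\bE\int_0^1e^{2X_y}(1+2|X_y'|)\ll\log^2y.
$$
So, with probability $1-O(1/L)$, we have $S_k(h)\ge-\log L$ for all $0\le k\le k_1$ and $0\le h\le1$.

Fix $h$, and let $\mathbf Q$ be the measure tilted by $|F(h)|^2$. Let $E$ be the event that $S_k=S_k(h)\ge-\log L$ for all $k\le k_1$. It is enough to show that $\bE_{\mathbf Q}(1-w(h))\ind_E=o(L^{-1/2})$. Under $\mathbf Q$ the variables $\re\omega_pp^{-1/2-ih}$ are independent, with means $1/p+O(p^{-2})$ and variances $\asymp1/p$. Thus $S_k$ is, up to a deterministic $O(1)$, a walk as in Lemma \ref{lem:ballot}. The event $\max S_k>L^2/2$ has probability $O(L^{-3})$. It remains to consider the part of $E$ on which $S_k\le L^{1/5}+1$ for some $k\in[k_0,k_1]$.

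The condition $\min_{k\le k_0}S_k\ge-\log L$ has probability $\ll L^{-1/2}\log L$. Condition on the walk up to $k_0$, and let $k_2=k_1-\lceil L^{3/5}\rceil$. One of the following must occur.
\begin{itemize}
\item The walk falls to $L^{1/5}+1$ by time $k_2$, and afterwards stays above $-\log L$. By Lemma \ref{lem:ballot}, applied at the first such time, this has probability $\ll L^{1/5-3/10}$.
\item We have $|S_{k_2}|\le L^{2/5}$. By the Berry--Esseen theorem this has probability $\ll L^{-1/10}$.
\item The walk moves by at least $L^{2/5}/2$ after time $k_2$. By Kolmogorov's inequality this has probability $\ll L^{-1/5}$.
\end{itemize}
The total is $O(L^{-3/5}\log L)$.
\end{proof}

\begin{lem}\label{lem:variance}
Both $\bE(\widetilde V-\overline V)^2$ and $\bE(\widetilde V_0-\overline V)^2$ are $O(L^{-10})$.
\end{lem}

\begin{proof}
We treat $\widetilde V$; for $\widetilde V_0$ omit the primes above $y_{k_1}$. We must bound from above the integral over $h_1,h_2\in[0,1]$ of $\bE\operatorname{Cov}(Z(h_1),Z(h_2)\mid\CF_{y_*})$. Put $d=|h_1-h_2|$. A prime $p$ contributes the factor
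\begin{equation}\label{eq:twopoint}
 1+\frac{2+2\cos(d\log p)}p+O(p^{-3/2})
\end{equation}
to $\bE|F(h_1)F(h_2)|^2$. By \eqref{eq:R}, $\|R(h)\|_4\le e^{O(\Delta)}$.

Suppose first that $d\le e^{-k_0}$. Bound the expected covariance by $\bE Z(h_1)Z(h_2)$, and take the largest $k\in\CK$ with $d\le e^{-k}$. Then
$$
 w(h_1)\ll\exp\big(2k-2L^{1/5}-2X_{y_k}(h_1)\big)+e^{-L^2}.
$$
The last term is negligible. We have $\bE|F_{y_k}(h_1)F_{y_k}(h_2)|^2e^{-2X_{y_k}(h_1)}\ll e^k$. By \eqref{eq:twopoint} and \eqref{eq:primesum}, the primes above $y_k$ contribute $e^{O(\Delta)}$ after normalisation. Hence
$$
 \bE Z(h_1)Z(h_2)\ll\exp\big(k-2L^{1/5}+O(\Delta)\big).
$$
The pairs belonging to a given $k$ have measure $O(e^{-k})$, so their total contribution is acceptable.

Now let $d>e^{-k_0}$. Apply Fourier inversion to each factor $\chi$, and use \eqref{eq:R} for $R$ and $\overline R$. This expresses $Z(h)\log z$ as an integral of products $\prod_{p\le z}G_p(h)$ against a measure of total variation $L^{O(|\CK|)}=e^{o(L)}$. If $E_p$ denotes the Euler factor at $p$, then
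$$
 G_p(h)=\begin{cases}
 |E_p(h)|^2\exp\big(is_p\re\omega_pp^{-1/2-ih}\big),&p\le y_{k_1},\\
 E_p(h+v/\log z)\overline{E_p(h+v'/\log z)},&p>y_{k_1}.
 \end{cases}
$$
Here $s_p\ll L^3$ is real, and is constant between consecutive points $y_k$, $k\in\CK$. By \eqref{eq:twopoint} and \eqref{eq:primesum},
\begin{equation}\label{eq:far}
 \bE|F_y(h_1)F_y(h_2)|^2\ll e^{2k_0}\log^2y.
\end{equation}
The parameters with $|v|$ or $|v'|$ above $e^{-k_0}(\log z)/10$ have total variation $e^{k_0-L+o(L)}$. They contribute $e^{3k_0-L+o(L)}$ to the expected covariance, and may be discarded.

Let $G_p$ and $G_p^*$ be the factors at $h_1$ and $h_2$ for any remaining parameters. For $p>y_*$, Taylor expansion gives
$$
 \frac{\bE G_pG_p^*}{\bE G_p\,\bE G_p^*}=1+\frac{\alpha p^{-id_1}+\alpha'p^{-id_2}}p+O\big(L^{O(1)}p^{-3/2}\big).
$$
Here $\alpha,\alpha'\ll L^6$ and $e^{-k_0}/2\le|d_1|,|d_2|\le2$, and these four numbers are constant on each of $O(L)$ ranges of $p$. By \eqref{eq:primesum}, the product of these ratios is $1+O(L^{O(1)}e^{k_0}/\log y_*)$. Also $\prod_{y_*<p\le z}\bE|G_p|\ll\log z/\log y_*$. The conditional covariance is therefore at most
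$$
 e^{o(L)}\frac{e^{k_0}}{\log y_*}\cdot\frac{|F_{y_*}(h_1)F_{y_*}(h_2)|^2}{\log^2y_*}.
$$
By \eqref{eq:far} its mean is at most $e^{3k_0-L/100+o(L)}=e^{-L/400+o(L)}$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:positive}]
Lemmas \ref{lem:harper}, \ref{lem:keep} and \ref{lem:variance} give $\bP(\overline V\ge cL^{-1/2})\ge c$. Fix $\lambda$ so large that $\bE(1-\Theta_\lambda)\le c/2$. Then
$$
 \bE\widetilde V\Theta_\lambda=\bE\overline V\Theta_\lambda\gg L^{-1/2},\qquad
 \bE\widetilde V^2\Theta_\lambda\ll\bE V_{y_*}^2\Theta_\lambda+L^{-10}\ll L^{-1}.
$$
Define $\widehat V$ by replacing $F(h)$ with $A_{y_{k_1}}(h)$ in the numerator of $Z(h)$. By \eqref{eq:approx} the two bounds hold for $\widehat V$. The polynomial $|A_{y_{k_1}}R|^2$ has height $z^2$, and its fixed moments are $(\log x)^{O(1)}$ by Lemma \ref{lem:hyper}. So, by Lemma \ref{lem:transfer}(a), the bounds also hold under $\bP'$. The Paley--Zygmund inequality gives $\widehat V\gg L^{-1/2}$ with $\bP'$-probability $\gg1$. Finally,
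$$
 \widehat V\ll I_z(0)+\frac1{\log z}\int_0^1|A_z-A_{y_{k_1}}R|^2\dee h,
$$
and the last term has $\bP'$-mean $O(L^{-2})$ by \eqref{eq:approx}. This proves \eqref{eq:positive}, and with it Proposition \ref{prop:chaos}.
\end{proof}

\section{Proof of Theorem \ref{thm:upper}}\label{sec:upper}

Fix the values $f(p)$ for all $p\le x/z$. Let $K=c_0T$, where $c_0>0$ is a small constant, so that $z^6\le K\le x^{1-2\eps}$. No implied constant below depends on $c_0$. Fix a smooth $\phi\ge0$, not identically zero, with support in $(1/e,1)$. Define
$$
 \ell_\tau(G)=-\int G(u)\frac{\mathrm d}{\mathrm du}\big(\phi(u/x)u^{-i\tau}\big)\dee u,\qquad
 c_\tau(N)=\sum_{m\le z}\frac{f(m)}{m^{i\tau}}\phi\Big(\frac mN\Big).
$$
Then $\ell_\tau(v_p)=p^{-i\tau}c_\tau(x/p)$, and $c_\tau$ is supported in $(1,ez)$. The Mellin transform of $\phi$ at $\frac12+it$ decays rapidly, and has modulus $\gg1$ for $0\le t\le1$. Plancherel's theorem gives
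\begin{equation}\label{eq:planch}
 \int_0^\infty|c_\tau|^2\frac{\mathrm dN}{N^2}\gg I_z(\tau)\log x,\qquad
 \int_0^\infty\big(|c_\tau|^2+|Nc_\tau'|^2\big)\frac{\mathrm dN}{N^2}\ll W_z(\tau)\log x.
\end{equation}

The integral $\int_z^{ez}|c_\tau|^2N^{-2}\dee N$ has $\rho_K$-mean $O(1)$. By Proposition \ref{prop:chaos} and Markov's inequality, the conditions
$$
 |\tau|\ll K,\qquad I_z(\tau)\gg L^{-1/2},\qquad W_z(\tau)\ll L^{-1/2},\qquad\int_z^{ez}|c_\tau|^2\frac{\mathrm dN}{N^2}\ll1
$$
hold together on a set of $\rho_K$-measure $\gg1$. This set has Lebesgue measure $\gg K$, so it contains a subset $\mathcal T$ of some translate of $\Z$ with $|\mathcal T|\gg K$. Let $B$ be the matrix $(\ell_\tau(v_p))$, indexed by $\tau\in\mathcal T$ and $x/z<p\le x$.

For $\tau\in\mathcal T$, the prime number theorem, partial summation and \eqref{eq:planch} give
$$
 \sum_{x/z<p\le x}|c_\tau(x/p)|^2\ge\frac x{\log x}\int_1^z|c_\tau|^2\frac{\mathrm dN}{N^2}-O\Big(\frac{xW_z(\tau)}{\log x}\Big)\gg xL^{-1/2}.
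$$
Thus $\|B\|_{\rm HS}^2\gg KxL^{-1/2}$.

To bound the operator norm, split the primes into ranges $(w/e,w]$ with $w=xe^{-j}\ge x/z$. For $p$ in such a range, Sobolev's inequality in the variable $\log N$ gives
$$
 \Big|\sum_\tau\alpha_\tau p^{-i\tau}c_\tau(x/p)\Big|^2
 \ll\int_{x/w}^{ex/w}\left(\Big|\sum_\tau\alpha_\tau p^{-i\tau}c_\tau(N)\Big|^2+\Big|\sum_\tau\alpha_\tau p^{-i\tau}Nc_\tau'(N)\Big|^2\right)\frac{\mathrm dN}N.
$$
Sum over $p$ by Lemma \ref{lem:sieve}, and then over $w$ by \eqref{eq:planch}. The result is $\ll x\sum_\tau|\alpha_\tau|^2W_z(\tau)$. Hence $\|B\|_{\rm op}^2\ll xL^{-1/2}$.

Suppose that $\|M_f-G\|\le D$. Bessel's inequality gives
$$
 \sum_{\tau\in\mathcal T}|\ell_\tau(M_f-G)|^2\ll K^2D^2=c_0KxL^{-1/2},
$$
and for small $c_0$ the left side is less than $\frac14\|B\|_{\rm HS}^2$. By \eqref{eq:linear} it equals $|B\xi-b|^2$, where $\xi=(f(p))_{x/z<p\le x}$ and $b$ is fixed. Lemma \ref{lem:ball} bounds the probability by $2e^{-cK}$, which proves Theorem \ref{thm:upper}. \qed

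\section{The lower bound}\label{sec:lower}

We now assume that $x^{1/3+\eps}\le D\le x^{1/2-\eps}$, so that $x^\eps\le T\le x^{1/3-2\eps}$. Recall that $\gamma=D^2/T=xL^{-1/2}T^{-2}$.

\subsection{Superpositions of dilates}

Partition $(x/z,x]$ into an even number of \emph{cells} $J$ of equal logarithmic length $\delta\asymp x^{-1/3}$. Lemma \ref{lem:short} applies to each cell, and
\begin{equation}\label{eq:sizes}
 xz^2\delta/\gamma\le Tx^{-\eps},\qquad xz^2\delta^2/\gamma\le1.
\end{equation}
For a measure $\nu$ on $(x/z,x]$ and $1\le y\le z$, put
$$
 \CM_y\nu(u)=\int\Psi_f(u/w,y)\dee\nu(w)=\sum_{\substack{m\le z\\ m\ y\text{-smooth}}}f(m)\,\nu\big((0,u/m]\big).
$$
A function $\beta$ is identified with the measure $\beta(w)\dee w$. By the triangle inequality,
\begin{equation}\label{eq:primitive}
 \|\CM_y\nu\|^2\le z^2\int_{x/z}^x\big|\nu((0,w])\big|^2\frac{\mathrm dw}w.
\end{equation}
In particular, moving a unit mass within one cell changes $\CM_y\nu$ by at most $z\sqrt\delta$ in norm.

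\begin{lem}\label{lem:control}
For every $\beta\in L^2(x/z,x]$ we have $\|\CM_z\beta\|_*^2\ll\log x\int|\beta|^2$.
\end{lem}

\begin{proof}
In \eqref{eq:cost}, distribute the mass $\int_J\beta$ equally among the primes of each cell $J$. Then $\sum|b_p|^2\ll\log x\int|\beta|^2$ by Lemma \ref{lem:short}. The difference $\nu$ between $\beta$ and this atomic measure satisfies $|\nu((0,w])|^2\le4|J|\int_J|\beta|^2$ for $w\in J$. By \eqref{eq:primitive} and \eqref{eq:sizes}, $\|\CM_z\nu\|^2/\gamma\ll\int|\beta|^2$.
\end{proof}

We use the orthonormal basis $e_0=1$, $e_j(u)=\sqrt2\cos(\pi j\log(x/u))$ of $\CH$. If $Y'(u)$ is the sum of $f(n)$ over those $n\le u$ that lie in a fixed set of $N$ integers, then orthogonality gives
\begin{equation}\label{eq:crude}
 \E|\langle Y',e_j\rangle|^2\ll\frac N{1+j^2}.
\end{equation}

\subsection{Conditional variances}

For a random element $G$ of $\CH$, put
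$$
 \CN(G)=\sum_{j\ge0}\E\log\Big(1+\gamma^{-1}\E\big[|\langle G,e_j\rangle|^2\bigm|\CF_{y_*}\big]\Big).
$$
Suppose that $y\ge y_*$, and that $S$ is the operator with $\langle Se,e\rangle=\E[|\langle G,e\rangle|^2\mid\CF_y]$. Hadamard's and Jensen's inequalities give
\begin{equation}\label{eq:hadamard}
 \E\log\det(1+S/\gamma)\le\CN(G).
\end{equation}

\begin{lem}\label{lem:dimension}
Let $\CR$ be a set of $y_*$-rough integers in $(x/z,x]$. Suppose that each cell $J\subset(x/\sqrt z,x]$ contains at most $\alpha|J|/\log y_*$ squarefree elements of $\CR$. Then $G(u)=\sum_{r\in\CR}f(r)\Psi_f(u/r,y_*)$ satisfies
$$
 \CN(G)\ll T\big(\sqrt\alpha+e^{-L^2}\big).
$$
\end{lem}

\begin{proof}
Write $g_w(u)=\Psi_f(\min(u/w,z),y_*)$ for $w>0$. The $j$th conditional variance is the sum of $\E|f(r)|^2\,|\langle g_r,e_j\rangle|^2$ over $r\in\CR$. Since $\log(1+t)$ is subadditive, we may treat parts of this sum separately.

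First take the $r$ that are at most $x/\sqrt z$ or are not squarefree. By \eqref{eq:rankin}, only $N\ll xe^{-3L^2}$ integers up to $x$ have such a rough part. By \eqref{eq:crude} and Jensen's inequality they contribute $\ll\sqrt{N/\gamma}\ll Te^{-L^2}$.

For any other $r$, lying in the cell $J$, use
$$
 |\langle g_r,e_j\rangle|^2\le\frac2{|J|}\int_J\big(|\langle g_w,e_j\rangle|^2+|\langle g_r-g_w,e_j\rangle|^2\big)\dee w.
$$
Summed over $r$ and $j$, the second terms are $O(xz^2\delta)$, which is acceptable by \eqref{eq:sizes}. For the first terms, with $s=\frac12+it$,
$$
 \left|\int_0^\infty\langle g_w,e_j\rangle w^{s-1}\dee w\right|
 =\left|\frac{A_{y_*}(t)}s\int_{x/e}^xe_j(u)u^{s-1}\dee u\right|
 \ll\frac{\sqrt x\,|A_{y_*}(t)|}{|s^2+\pi^2j^2|}.
$$
By Plancherel's theorem their sum over $r$, divided by $\gamma$, is therefore
$$
 \ll\frac{\alpha T^2L^{1/2}}{1+j^2}\big(W_{y_*}(\pi j)+W_{y_*}(-\pi j)\big).
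$$
The indices $j\le z^6$ contribute $O(z^6\log x)$ to $\CN(G)$ trivially. The function $W_{y_*}$ varies by a bounded factor on bounded intervals, so \eqref{eq:chaos-up} gives $\sum_{j\le K}W_{y_*}(\pm\pi j)^{2/3}\ll KL^{-1/3}$ for $K\ge z^6$. Using $\log(1+t)\le\frac32\log(1+t^{2/3})$ and Jensen's inequality, we find that the range $K/2<j\le K$ contributes
$$
 \ll K\log\big(1+(\alpha T^2/K^2)^{2/3}\big).
$$
The sum of this over dyadic $K$ is $O(\sqrt\alpha\,T)$.
\end{proof}

The prime sum in \eqref{eq:linear} has the form in Lemma \ref{lem:dimension}, with $\alpha\ll1$ by Lemma \ref{lem:short}. Its covariance given $\CF_z$ is $\Sigma$. So \eqref{eq:hadamard} proves the first assertion of Proposition \ref{prop:cost}.

\subsection{Cancelling the smooth part}

Choose $k_*$ with $10L\le2^{k_*}<20L$, and put $z_k=z^{2^{-k}}$ for $0\le k\le k_*$. Note that $z_{k_*}>y_*$. Let $n_k$ denote the $z_k$-rough part of $n$. Decompose
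$$
 Y=\sum_{k=0}^{k_*}Y_k+Y',
$$
where $Y_k$ contains the terms for which $k$ is the least index with $n_k>x/z$, and $Y'$ contains those with $n_{k_*}\le x/z$. Whether $n$ belongs to the $k$th layer depends only on $n_k$. Hence
$$
 Y_k(u)=\sum_{r\in\CR_k}f(r)\Psi_f(u/r,z_k)
$$
for a set $\CR_k$ of $z_k$-rough integers in $(x/z,x]$. In the Rademacher model we keep only its squarefree elements.

\begin{lem}\label{lem:thin}
For every fixed $A>0$, uniformly for $0\le k\le k_*$, we have $\CN(Y_k)\ll_AT(e^{-A2^k}+e^{-L^2})$.
\end{lem}

\begin{proof}
Grouping the terms by their $y_*$-rough parts puts $Y_k$ in the form of Lemma \ref{lem:dimension}. For $k=0$ we take $\alpha\ll1$. For $k\ge1$, any relevant $r>x/\sqrt z$ has $r/r_{k-1}>\sqrt z$. Let $g$ be multiplicative with squarefree support, where $g(p)=0$ for $p\le y_*$, $g(p)=p^{8A/\log z_{k-1}}$ for $y_*<p\le z_{k-1}$, and $g(p)=1$ otherwise. Then $g(r)\ge\exp(2A\cdot2^k)$ for each such squarefree $r$. Lemma \ref{lem:short} gives $\sum_{r\in J}g(r)\ll_A|J|/\log y_*$. So we may take $\alpha\ll_A\exp(-2A\cdot2^k)$.
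\end{proof}

\begin{lem}\label{lem:invert}
There is $C=C(\eps)$ such that $\E\|Y_k\|_*^2\ll e^{C2^k}(\CN(Y_k)+Tx^{-\eps})$ for $0\le k\le k_*$.
\end{lem}

\begin{proof}
Write $\E_k$ for expectation given $\CF_{z_k}$. The entries of $\xi=(f(r))_{r\in\CR_k}$ are orthonormal under $\E_k$. Let $U\colon\ell^2(\CR_k)\to L^2(x/z,x]$ spread the mass at each $r$ uniformly over its cell. Then $\|U\|_{\rm op}^2\ll1/\log z_k$ by Lemma \ref{lem:short}. The operator $B=\CM_{z_k}U$ is $\CF_{z_k}$-measurable, and \eqref{eq:primitive} gives
$$
 \E_k\|Y_k-B\xi\|^2\le xz^2\delta.
$$
Let $d=\operatorname{tr}\min(1,B^*B/\gamma)$. Since $d\ll\log\det(1+BB^*/\gamma)$, it follows from \eqref{eq:hadamard} and \eqref{eq:sizes} that
\begin{equation}\label{eq:d}
 \E d\ll\CN(B\xi)\ll\CN(Y_k)+Tx^{-\eps}.
\end{equation}
Let $\Pi$ project onto the eigenvectors of $B^*B$ with eigenvalue above $\gamma$, and put $\beta=U\Pi\xi$. The rank of $\Pi$ is at most $d$, so
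$$
 \E_k\int|\beta|^2\ll\frac d{\log z_k},\qquad\E_k\|B(1-\Pi)\xi\|^2\le\gamma d.
$$
As $\|G\|_*^2\le\|G\|^2/\gamma$, it remains to bound the norm of $B\Pi\xi=\CM_{z_k}\beta$.

Let $H(s)=\sum_mh(m)m^{-s}$ be the reciprocal of the Euler product of $f$ over $z_k<p\le z$. It converges absolutely for $\re s>0$, and $\Psi_f(u,z_k)=\sum_mh(m)\Psi_f(u/m,z)$. Consequently
$$
 \CM_{z_k}\beta=\CM_z\widetilde\beta,\qquad\widetilde\beta(w)=\sum_m\frac{h(m)}m\beta\Big(\frac wm\Big).
$$
Here $\widetilde\beta$ vanishes for $w\le x/z$, and its values for $w>x$ play no role. Put $\widehat\beta(t)=\int\beta(w)w^{-1/2-it}\dee w$. By Plancherel's theorem,
$$
 \int_0^\infty|\widetilde\beta|^2=\frac1{2\pi}\int_\R|H(\tfrac12+it)|^2|\widehat\beta(t)|^2\dee t.
$$
In both models $\E_k|H(\frac12+it)|^4=\prod_{z_k<p\le z}(1+O(1/p))\le e^{O(k+1)}$. Also $\widehat\beta(t)$ is a linear combination of the $f(r)$, $r\in\CR_k$, with $\CF_{z_k}$-measurable coefficients. Each $r$ has at most $\log x/\log z_k\ll2^k$ prime factors, so Lemma \ref{lem:hyper} gives
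$$
 \big(\E_k|\widehat\beta(t)|^4\big)^{1/2}\le e^{O(2^k)}\E_k|\widehat\beta(t)|^2.
$$
By Cauchy--Schwarz, $\E_k\int|\widetilde\beta|^2\le e^{O(2^k)}d/\log x$. Lemma \ref{lem:control} and \eqref{eq:d} finish the proof.
\end{proof}

\begin{lem}\label{lem:rest}
We have $\E\|Y'\|_*^2\ll T$.
\end{lem}

\begin{proof}
An integer counted in $Y'$ is either at most $x/\sqrt z$, or has $z_{k_*}$-smooth part above $\sqrt z$. By \eqref{eq:rankin} there are $N\ll x/\log x$ such integers up to $x$.

Put $c_j=\langle Y',e_j\rangle$ and $G=\sum_{j\le T}c_je_j$. By \eqref{eq:crude}, $\E\|Y'-G\|^2/\gamma\ll N/(T\gamma)\ll T$. Extend $G$ linearly to $[x/e^2,x/e]$ so that it vanishes at $x/e^2$, and let $\beta=G'$ on $(x/e^2,x]$ and $\beta=0$ elsewhere. Then
$$
 G=\CM_1\beta,\qquad\int|\beta|^2\ll\frac1x\sum_{j\le T}(1+j^2)|c_j|^2.
$$
Apply the inversion in the previous proof with $z_k$ replaced by $1$. Only the terms $m\le7$ contribute to $\widetilde\beta$ on $(0,x]$, so $\int_0^x|\widetilde\beta|^2\ll\int|\beta|^2$. Lemma \ref{lem:control} and \eqref{eq:crude} give $\E\|G\|_*^2\ll TN(\log x)/x\ll T$.
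\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Proposition \ref{prop:cost}]
The first assertion was proved after Lemma \ref{lem:dimension}. For the second, take $A=C+2$ in Lemma \ref{lem:thin}, where $C$ is as in Lemma \ref{lem:invert}. Since $2^{k_*}\ll L$, we obtain $\E\|Y_k\|_*\ll\sqrt T\exp(-2^k)$ for all $k\le k_*$. Sum over $k$ and add Lemma \ref{lem:rest}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The upper bound for the probability follows from Theorem \ref{thm:upper}. For the lower bound, Proposition \ref{prop:cost} and Markov's inequality give a constant $C_1$ such that
$$
 \|Y\|_*^2+\log\det(1+\Sigma/\gamma)\le C_1T
$$
on an $\CF_{x/z}$-measurable event of probability at least $1/2$. We have $\|v_p\|^2\le z^2$, whereas $\gamma/T=(D/T)^2\ge x^{6\eps}$. So on this event Lemma \ref{lem:steer} applies to \eqref{eq:linear}, conditionally on $\CF_{x/z}$, with $H=C_1T$. It gives
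$$
 \P\big(\|M_f\|_x^2\le4C_1D^2\big)\ge\tfrac12e^{-10C_1T}.
$$
Applying this with $\eps/2$ in place of $\eps$, and with $D$ divided by a suitable constant, proves the theorem.
\end{proof}

\section*{Declaration on the use of AI}

The arguments and the text of this paper were produced by an AI system.

\end{document}
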